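% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=\magstep1
\pagewidth{5.2in}
\pageheight{7.6in}
\define\vol{\operatorname{vol}}
\define\re{\operatorname{Re}}
\define\im{\operatorname{Im}}

\topmatter
\title On the lower bound in the volume conjecture
for hyperbolic links and graphs \endtitle
\endtopmatter

\document

\head 1. Introduction \endhead

In [1], R.M. Kashaev defined link invariants $\langle L\rangle_N$,
and in [2] he conjectured that
$$\lim_{N\to\infty}{2\pi\over N}\log|\langle L\rangle_N|=\vol(S^3\setminus L)$$
for hyperbolic $L$.
H. Murakami and J. Murakami [3] identified $\langle L\rangle_N$
with a value of the colored Jones polynomial.
Y. Yokota [4] then matched the factorials in $\langle L\rangle_N$ with ideal tetrahedra
and outlined a proof that rests on two assumptions.
The second, that the contour of integration can be brought to the geometric saddle point,
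is needed to rule out cancellation in an oscillating sum.

Since then, the conjecture has been proved
for hyperbolic knots with at most seven crossings by T. Ohtsuki and Yokota [5, 6],
and twist knots and double twist knots are treated in [7, 8].
This conjecture or its variants are also known
for families built from regular ideal octahedra [9, 10, 11]
and for Dehn fillings close to such manifolds [12].
In these works the cancellation is controlled by an explicit knowledge of the geometry.

The purpose of this article is to prove the lower bound in the conjecture,
with the sharp constant, for a class of links whose geometry is not explicit.
Let a sphere $S$ divide $S^3$ into two balls,
and let $\tau$ be a trivial tangle with $b\ge2$ arcs in one of them.
Let $P$ be {\it any} system of $2b-3$ disjoint circles
that cuts $S\setminus\tau$ into pairs of pants.
We denote by $L(\tau,P)$ the union of $P$, $\tau$ and the mirror image of $\tau$ in $S$.

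\proclaim{Theorem 1}
If $L=L(\tau,P)$ is hyperbolic, then
$$\liminf_{N\to\infty}{2\pi\over N}\log|\langle L\rangle_N|\ge\vol(S^3\setminus L).$$
\endproclaim

The simplest example is the Borromean rings.
In general $P$ may be moved by an arbitrary braid, with no condition on twisting,
and the double of every maximally cusped structure on the complement of $\tau$ occurs.

Theorem 1 comes from a theorem on knotted trivalent graphs $\Gamma$,
for which versions of the volume conjecture were proposed in [9, 13].
The volume $\vol(\Gamma)$ and the invariant $\langle\Gamma,c\rangle_N$ of a coloring $c$
are recalled in Sections 2 and 3.

\proclaim{Theorem 2}
Let $\Gamma\subset S^3$ be a hyperbolic trivalent graph whose exterior is a handlebody.
There is a constant $K$ with the following property.
Given an integer $k_e\ge K+2$ for each edge $e$,
there are colorings $c^N$ with $|c^N_e-(N-k_e)|\le K$ such that
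$$\liminf_{N\to\infty}{2\pi\over N}\log|\langle\Gamma,c^N\rangle_N|\ge\vol(\Gamma).$$
\endproclaim

This applies to every hyperbolic graph
obtained from a knot by adding a system of unknotting tunnels.
These results fall short of the full conjecture.
We do not prove the matching upper bounds,
and Theorem 1 does not cover knots.

The proof never deforms the oscillating sum.
Instead we find an exact linear relation among boundedly many invariants
whose coefficients are exponentially small and whose constant term is not,
so that one of the invariants must be large.
The coefficients come from the $6j$-symbols of the modular double,
and they are small by convexity.
This use of angle structures is due to J.E. Andersen and Kashaev [14],
and was developed in [15] and, for the $6j$-symbols used here,
by T. Liu, S. Ming, X. Sun, B. Wu and T. Yang [16].
The relation is a difference analogue of the twisted period relations of [17].
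It was also suggested by the evaluation of state integrals at rational points in [18]
and by the quantum modularity of [19].

\head 2. Ideal triangulations \endhead

Let $\Gamma\subset S^3$ be a connected trivalent graph with $V$ vertices,
and let $M$ be $S^3$ with small open balls around the vertices removed.
We suppose that $\Gamma$ is {\it hyperbolic}, that is,
$M\setminus\Gamma$ has a complete hyperbolic metric with geodesic boundary
and finite volume $\vol(\Gamma)$.
An ideal triangulation of $M$ is a triangulation of $S^3$, not necessarily simplicial,
whose vertices are those of $\Gamma$.

By [20], six positive numbers are the dihedral angles
of a compact truncated hyperideal tetrahedron
if and only if their sum at each vertex is less than $\pi$.
The volume extends continuously to the closure of this set of angles [21].
The next lemma follows an argument of [22].

\proclaim{Lemma 3}
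There is an ideal triangulation $\Cal T$ of $M$, containing the edges of $\Gamma$,
with the following property.
For every $\varepsilon>0$, its tetrahedra can be given such angles so that
the total angle at each edge outside $\Gamma$ is $2\pi$
and the total volume exceeds $\vol(\Gamma)-\varepsilon$.
\endproclaim

\demo{Proof}
Kojima's decomposition [23, 24] divides $M\setminus\Gamma$
into convex truncated polyhedra with hyperideal vertices.
The edges of $\Gamma$ appear in it as edges of length zero and angle zero.
Subdivide each polyhedron by coning from a vertex,
after dividing each face by the diagonals from one of its vertices.
The two fans that a face receives from its two sides are related by diagonal exchanges
that use only diagonals of these fans.
For each exchange insert a flat tetrahedron,
with angle $\pi$ at the two diagonals and $0$ elsewhere.

This gives $\Cal T$.
Each edge outside $\Gamma$ has total angle $2\pi$
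and has a positive angle in some tetrahedron that is not flat.
The vertex sums of such a tetrahedron are less than $\pi$.
Replace the angles $\pi,0$ of the flat tetrahedra by $\pi-3\eta,\eta$,
replace the remaining zero angles by $\eta$,
and restore each total angle $2\pi$ in a tetrahedron that was not flat.
For small $\eta>0$ this has the required properties. \qed
\enddemo

We next attach an integral to a tetrahedron.
For a large real number $\kappa$, put
$$q^x=e^{2\pi ix/\kappa},\qquad\{x\}=2\sin(\pi x/\kappa),\qquad[x]=\{x\}/\{1\}.$$
Let $\varphi(x)=S_\beta(\beta(x+1))$,
where $S_\beta$ is the double sine function and $\beta=\kappa^{-1/2}$.
It has no zeros or poles in $-1<\re x<\kappa$, and
$$\gathered
\varphi(x)=\{x\}\varphi(x-1),\qquad\varphi(x+\kappa)=-2\sin(\pi x)\varphi(x),\\
\varphi(x)\varphi(\kappa-1-x)=1,\qquad\varphi(0)=\kappa^{-1/2}.
\endgathered\tag1$$
On closed vertical substrips of $0<\re v<1$, and for bounded real $k$, we have [15, 16]
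$$\log|\varphi(\kappa v+k)|=\kappa h(v)+O(1+|\im v|),\qquad
h(v)=\re\int_{1/2}^v\log(2\sin\pi v')\,dv'.\tag2$$
For variables $t=(t_1,\dots,t_6)$ on the edges of the tetrahedron, put
$$\gather
T_1=t_1+t_2+t_3,\quad T_2=t_1+t_5+t_6,\quad T_3=t_2+t_4+t_6,\quad T_4=t_3+t_4+t_5,\\
Q_1=t_1+t_2+t_4+t_5,\quad Q_2=t_1+t_3+t_4+t_6,\quad Q_3=t_2+t_3+t_5+t_6,
\endgather$$
so that the $T_i$ correspond to the faces.
For small $\delta>0$,
let $\Omega_\delta$ be the tube given by $|\re t_e-(\kappa-1)/2|<\delta\kappa$ for all $e$.
On it we define
$$\align
D(a,b,c)&=\varphi(a+b-c)\varphi(b+c-a)\varphi(c+a-b)\varphi(2\kappa-2-a-b-c),\\
E(u;t)&=\varphi(2\kappa-3-u)\prod_{i=1}^4\varphi(u-T_i)\prod_{k=1}^3\varphi(Q_k-u-1),\\
B(t)&=\int_{\re u=7\kappa/4}E(u;t)\,du,\qquad\hat B(t)=B(t)/\Pi(t).
\endalign$$
Here $\Pi$ is the product of $D^{1/2}$ over the four faces,
with the branch equal to $1$ at the center of the tube.
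The integrand decays like $e^{-2\pi|\im u|}$.

Let $w_e$ be the reflection $t_e\mapsto\kappa-1-t_e$.
By (1), it inverts $D$ for the two faces that contain $e$.
Up to a constant, $\hat B$ is the $6j$-symbol of the modular double
with parameters $\beta(t_e+1)$,
and its reflection symmetry [25, 16] reads
$$\hat B(w_et)=\hat B(t).\tag3$$

We also use the volume formula of [26], in the form given in [16]. Put
$$U(t,\xi)=h(2-\xi)+\sum_{i=1}^4h(\xi-T_i)+\sum_{k=1}^3h(Q_k-\xi).$$
Suppose a compact truncated hyperideal tetrahedron
has angles $\theta_e$, edge lengths $\ell_e$ and volume $v$,
and let $t_e=1/2+i\ell_e/2\pi$.
Then $U(t,\cdot)$ has a critical point $\xi_0$ with $3/2<\re\xi_0<2$, and
$$U(t,\xi_0)=-{1\over\pi}\Bigl(v+{1\over2}\sum_e\theta_e\ell_e\Bigr).\tag4$$

\proclaim{Proposition 4}
For such a tetrahedron and $\varepsilon>0$, there are $\delta,c>0$ such that,
for large $\kappa$ and $t\in\Omega_\delta$,
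$$\log|\hat B(t)|\le-{\kappa\over\pi}(v-\varepsilon)-\sum_e(\theta_e+c)|\im t_e|.$$
\endproclaim

\demo{Proof}
We have $\partial_yh(x+iy)=-\arctan(\cot\pi x\tanh\pi y)$.
So $h$ is strictly concave on vertical lines with $0<x<1/2$, and vanishes on $x=1/2$.
Fix $\re t_e=1/2$ and $\re\xi=\re\xi_0$ in $U$.
All eight arguments of $h$ then have real part in $(0,1/2)$,
so $U$ has negative definite Hessian in $y=(\im t,\im\xi)\in\Bbb R^7$.
By (4) and the Schl\"afli formula, its tangent function at the point in (4) is
$-v/\pi-\sum\theta_ey_e$.
Hence, for some $c>0$,
$$U\le-(v-\varepsilon/2)/\pi-\sum_e\theta_ey_e-2c\|y\|_1\qquad(y\in\Bbb R^7).$$
Moving real parts by $O(\delta)$ changes $h$ by $O(\delta(1+\|y\|_1))$.
Now move the contour of $B$ to $\re u=\kappa\re\xi_0$ and apply (2) to $E$ and $\Pi$.
For small $\delta$ this proves the bound when all $\im t_e\ge0$,
and (3) gives it in general. \qed
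\enddemo

\head 3. Kashaev's invariants \endhead

We use the Kauffman bracket with $A=q^{1/4}$ and the recoupling theory of [27].
The color $a$ means the projector on $a$ strands.
Up to a factor of modulus one, $\langle L\rangle_N$ is
the limit as $\kappa\to N$ of the bracket of $L$, colored by $p=N-1$, divided by $[N]$;
see [3].
The letter $C$ denotes constants independent of $N$ and $\kappa$.

Fix a framing of $\Gamma$, and let $J(c)$ be its bracket with an admissible coloring $c$.
A vertex with colors $a,b,c$ and $T=(a+b+c)/2$ has the theta coefficient
$$\Theta(a,b,c)=(-1)^T{[T+1]!\,[T-a]!\,[T-b]!\,[T-c]!\over[a]!\,[b]!\,[c]!}.$$
We call a coloring {\it deep} if its colors are at most $p$ and $T\ge p$ at every vertex.
Then $\Theta$ has a simple zero at $\kappa=N$,
and $\Theta'=\lim_{\kappa\to N}\Theta/[N]$ has the sign $(-1)^p$.
The part of $\Gamma$ outside a ball around one vertex is a multiple of a vertex,
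with a coefficient regular at $\kappa=N$.
So $J(c)$ vanishes at $\kappa=N$ too, and we put
$$\langle\Gamma,c\rangle_N=\prod_v|\Theta'_v|^{-1/2}\lim_{\kappa\to N}{J(c)\over[N]}.$$

Given $\tau$ and $P$, let $\Gamma(\tau,P)$ be the union of $\tau$
and the tree dual to $P$ in the other ball.
The complement of $L(\tau,P)$ is the double of $M\setminus\Gamma(\tau,P)$.
If the link is hyperbolic, the reflection in $S$ is realized by an isometry.
So the graph is hyperbolic and has half the volume of the link.

\proclaim{Proposition 5}
For $L=L(\tau,P)$ and $\Gamma=\Gamma(\tau,P)$,
$$|\langle L\rangle_N|=N^{2b-3}\sum_c2^{o(c)}|\langle\Gamma,c\rangle_N|^2,$$
where $c$ runs over the deep colorings that assign $p$ to the arcs of $\tau$,
and $o(c)$ is the number of edges of color less than $p$.
\endproclaim

\demo{Proof}
Consider two parallel edges of colors $a,a'\le p$.
Let $I_c$ be the graph that joins them into an edge of color $c$ and splits them again.
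A circle of color $p$ around the two edges acts as $\sum_c\lambda_cE_c$, where
$$\lambda_c=(-1)^p{[N(c+1)]\over[c+1]},\qquad E_c={(-1)^c[c+1]\over\Theta(a,a',c)}I_c.$$
The $E_c$ are the spectral projections of the circle of color $1$,
whose eigenvalues are $-2\cos(\pi(c+1)/\kappa)$.
At $\kappa=N$ these coincide only for pairs $c<p$ and $\bar c=2p-c$.
So $E_c+E_{\bar c}$ is regular there if both colors occur, and an unpaired $E_c$ is regular.
Every $c>p$ is paired, and $c<p$ is paired exactly when $a+a'+c\ge2p$.
As $\kappa\to N$, we have $\lambda_p\to N$, $\lambda_c\to0$ for $c\ne p$, and
$$(\lambda_c-\lambda_{\bar c})/[N]\to(-1)^{p+c}\,2N/[c+1].$$
Thus, at $\kappa=N$, the circle acts as
$$\sum_{c\le p,\ a+a'+c\ge2p}{(2-\delta_{c,p})N\over|\Theta'(a,a',c)|}\,I_c.$$

Choose a root vertex $v_0$ of the tree that is adjacent to an arc of $\tau$.
Apply this formula to the circles of $P$, working from the leaves toward $v_0$.
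In each resulting diagram only the three edges at $v_0$ cross $S$,
and the two sides are mirror images.
Its bracket is therefore $|J(c)|^2/\Theta_{v_0}$ for real $\kappa$ near $N$.
The condition $T\ge p$ holds at $v_0$ because one color there is $p$.
Divide by $[N]$ and let $\kappa\to N$. All terms have the sign $(-1)^p$. \qed
\enddemo

Suppose now that the exterior of $\Gamma$ is a handlebody.
Let $\alpha$ be a fixed framed graph with bounded colors,
either disjoint from $\Gamma$ or attached to its edges.
By pushing $\alpha$ off a spine of the handlebody,
we place it in a regular neighborhood of $\Gamma$.
Choose a meridian disk for each edge $e$.
Let $c_e$ be the color of $\Gamma$ at this disk,
and let $n_e$ be the total color of the strands of $\alpha$ through it.
We write $J(c;\alpha)$ for the bracket of $\Gamma\cup\alpha$.

\proclaim{Lemma 6}
Suppose that the colors on $\Gamma$ lie within a fixed distance of $N$,
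and that they and the numbers $c_e+n_e$ are at most $p$.
Then, for $|\kappa-N|\le1/4$,
$$J(c;\alpha)=\sum_{|c'_e-c_e|\le n_e}\rho_{c'}J(c'),\qquad|\rho_{c'}|\le N^C.$$
\endproclaim

\demo{Proof}
Fuse the strands through each disk.
Each of the remaining balls contains a skein with three legs,
which is a multiple of a vertex.
This gives the expansion.
Only projectors of color at most $p$ are used, so $\rho_{c'}$ is regular at $\kappa=N$.

We can compute $\rho_{c'}$ by expanding $\alpha$ into strands of color $1$
and absorbing them one at a time.
This takes a bounded number of fusions, half twists and recouplings,
each with an edge of color $1$.
By the formulas in [27], $\rho_{c'}$ is thus a sum of boundedly many products
of boundedly many factors $A^n$ and $[n]^{\pm1}$.
Here $n=O(N)$, and in $[n]$ it is a nonzero integer
within a bounded distance of $0$, $N/2$, $N$ or $3N/2$.
These factors have no poles in $0<|\kappa-N|\le1/4$
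and are at most $N^C$ on the boundary circle.
The maximum principle gives the bound. \qed
\enddemo

\proclaim{Lemma 7}
For $\Gamma=\Gamma(\tau,P)$ there is a constant $K'$ with the following property.
Let $c$ be a deep coloring within a fixed distance of $N$,
with colors at most $p-K'$ on the tree,
and let $e$ be an arc of $\tau$ with $c_e<p$.
Then $|\langle\Gamma,c\rangle_N|\le N^C|\langle\Gamma,c'\rangle_N|$
for a coloring $c'$ that has $c'_e=c_e+1$, agrees with $c$ on the other arcs,
and differs from $c$ by at most $K'$ on the tree.
\endproclaim

\demo{Proof}
Let $Z$ be the cycle formed by $e$ and a path in the tree.
Let $c^+$ be $c$ increased by one along $Z$,
and add a curve of color $1$ parallel to $Z$.
Along an edge of color $a$ in $c^+$, fusion gives the colors $a+1$ and $a-1$.
A full turn of the curve around the edge multiplies these two terms
by $A^{2a}$ and $A^{-2a-4}$.
On every edge of $Z$, insert this turn minus $A^{2a}$ times the identity.
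Only the coloring $c$ survives.

Each edge of $Z$ contributes a factor of modulus $\{a+1\}[a]/[a+1]=\{a\}$.
Each vertex of $Z$, with colors $a,a'$ on $Z$ and third color $a''$,
contributes $\pm[T+1][T-a'']/[a][a']$.
At $\kappa=N$ these factors have modulus between $N^{-C}$ and $N^C$.
Hence $J(c)$ is a combination, with coefficients at most $N^C$,
of the brackets $J(c^+;\alpha)$ of finitely many fixed curves $\alpha$.

Since $\tau$ is trivial, each $\alpha$ can be isotoped into the ball containing the tree,
where it misses meridian disks of all arcs.
Now apply Lemma 6, and note that a bounded change of colors
changes $|\Theta'|$ by a factor at most $N^C$. \qed
\enddemo

Theorem 1 now follows from Theorem 2.
Take $k_e=K+2$ on the arcs, and take $k_e$ sufficiently large on the tree.
After at most $b(2K+1)$ applications of Lemma 7, all arcs have the color $p$.
By Proposition 5,
$$|\langle L\rangle_N|\ge N^{-C}|\langle\Gamma,c^N\rangle_N|^2,$$
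and $\vol(S^3\setminus L)=2\vol(\Gamma)$.
It remains to prove Theorem 2.

\head 4. Difference equations \endhead

In this section we consider one tetrahedron, with even colors $2j_1,\dots,2j_6$.
We evaluate $T_i,Q_k$ at $j$, and put $Q_4=-2$ and
$$\gather
F(x;j)={(-1)^x\{x+1\}!\over\prod_{i=1}^4\{x-T_i\}!\prod_{k=1}^3\{Q_k-x\}!},\qquad
R(j)=\sum_xF(x;j),\\
\Delta(a,b,c)=(-1)^{a+b+c}{\{a+b-c\}!\{b+c-a\}!\{c+a-b\}!\over\{a+b+c+1\}!}.
\endgather$$
Up to the usual factorials, $R$ is the bracket of the dual tetrahedral graph.
We write $j+e$ for $j$ with $j_e$ increased by one, and $S_e$ for this shift.
Let $z_e=q^{j_e}$.
Let $\Cal O$ be the ring $\Bbb C(q^{1/2})[z_1^{\pm1},\dots,z_6^{\pm1}]$ with the binomials
$$1-q^{2j_e+l},\qquad1-q^{Q_k-T_i+l}\qquad(1\le i,k\le4,\ l\in\Bbb Z)\tag5$$
inverted. Put
$$\gather
a_+=\prod_{k=1,2}\ \prod_{i=3,4}\{Q_k-T_i+1\},\qquad
a_-=\prod_{i=1,2}\{T_i+1\}\{Q_3-T_i+1\},\\
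\alpha_+={a_+\over\{2j_1+1\}\{2j_1+2\}},\qquad
\alpha_-={a_-\over\{2j_1\}\{2j_1+1\}}.
\endgather$$

Let $\mu$ be the meridian of the first edge of the tetrahedral graph.
Let $\mu'$ be the curve, on the four-holed sphere around this edge and its two vertices,
that is isotopic to the meridian of the fourth edge.
The standard formulas for curve operators [27, 28] say that
$\mu$ acts on $R$ by $\chi(j_1)=-2\cos(\pi(2j_1+1)/\kappa)$,
and that $\mu'$ acts by $\pm(\alpha_+S_1+\alpha_-S_1^{-1})+\alpha_0$.
Here $\alpha_0\in\Cal O$ is independent of $j_4$ and regular at $q=1$.
In particular, we have Racah's equation
$$(\alpha_+S_1+\alpha_-S_1^{-1})R=\pm(\chi(j_4)-\alpha_0)R,\tag6$$
and the commutator of $\mu$ and $\mu'$ acts by $\pm\{1\}G$, where
$$G=(a_+S_1-a_-S_1^{-1})/\{2j_1+1\}.$$
Thus $\{1\}GR$ is obtained by inserting a fixed difference of two links
in the exterior of the graph.

We now describe the equations satisfied by the pair $(R,GR)$. Put $\zeta=q^x$ and
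$$n(x)=\prod_{k=1}^4\{x-Q_k\},\qquad d(x)=\prod_{i=1}^4\{x-T_i\},$$
so that $F(x)n(x)=F(x+1)d(x+1)$.
Both are Laurent polynomials in $\zeta$ with exponents from $-2$ to $2$.
The resultant of any shift of $n$ with any shift of $d$ is a unit of $\Cal O$.
Let $\Cal E_{k,l}$ consist of the functions
$$g={f(\zeta)\over d(x+1)\cdots d(x+k)\,n(x-1)\cdots n(x-l)},\qquad
f\in\Cal O[\zeta^{\pm1}],$$
that are finite at $\zeta=0,\infty$.
Let $\Cal E$ be their union, and put $\Cal E^+=\Cal E+\Cal O\zeta+\Cal O\zeta^{-1}$.
We regard $g$ as standing for the summand $Fg$, and so define
$$(\sigma g)(x)={n(x)\over d(x+1)}g(x+1),\qquad
(S_eg)(x;j)={F(x;j+e)\over F(x;j)}g(x;j+e).$$
These commuting bijections preserve $\Cal E$ and $\Cal E^+$.
Since $\sum_{k\le4}Q_k=\sum_iT_i-2$, we have $(1-\sigma)\zeta^{\pm1}\in\Cal E$.
So the $S_e$ act on
$$\Cal M=\Cal E/(1-\sigma)\Cal E^+.$$

\proclaim{Lemma 8}
The $\Cal O$-module $\Cal M$ is free with basis $1,G1$.
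Define $X_e\in GL_2(\Cal O)$ by $S_e(1,G1)=(1,G1)X_e$.
Then the lower left entry of $X_1$ is a unit.
The function $B^*(t)=\hat B(t)/\Pi(t)$ satisfies
$$(B^*,GB^*)(t+e)=(B^*,GB^*)(t)X_e(q^t),$$
and $B^*,GB^*$ are linearly independent over $\Bbb C(q^{1/2},z)$.
\endproclaim

\demo{Proof}
The map $\sigma$ takes $\Cal E_{k,l}$ onto $\Cal E_{k+1,l-1}$,
and partial fractions give $\Cal E_{k,l}=\Cal E_{k,0}+\Cal E_{0,l}$.
By induction on $k+l$, every class has a representative in $\Cal E_{0,1}$.
Taking numerators identifies $\Cal E_{0,1}/\Cal O1$ with $\Cal O[\zeta^{\pm1}]/(n(x-1))$.
This has the basis $d\zeta^{-1},d,d\zeta,d\zeta^2$.
Up to units, the first three are the relations $(1-\sigma^{-1})\zeta^k$ with $k=-1,0,1$.

For $g\in\Cal E_{0,1}$, let $\lambda(g)$ be $2\pi/\kappa$ times
the sum of the residues of $(g/d)\,dx$ at the zeros of $n(x-1)$ modulo $\kappa$.
By the residue theorem, $\lambda$ vanishes on the first three basis elements
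and is a unit on the fourth.
Hence $1$ and any $g$ for which $\lambda(g)$ is a unit generate $\Cal M$. Now
$$S_11={\{x-T_1\}\{x-T_2\}\over\{x-Q_1-1\}\{x-Q_2-1\}},\qquad
\sigma^{-1}S_1^{-1}1={\{x-T_3\}\{x-T_4\}\over\{x-Q_3-1\}\{x+1\}}.$$
Using $\{v-a\}\{v-b\}-\{u-a\}\{u-b\}=\{v-u\}\{u+v-a-b\}$,
we find that $\lambda$ takes the values $-\{2j_1+2\}/a_+$ and $\{2j_1\}/a_-$ on these.
It follows that
$$\lambda(G1)=-[2],\qquad\lambda(\alpha_+S_11+\alpha_-S_1^{-1}1)=0.$$
So $1,G1$ generate $\Cal M$, and $\alpha_+S_11+\alpha_-S_1^{-1}1$ is a multiple of $1$.
Summation against $F$ for generic $q$ shows that the multiple is the one in (6).

By (1), the function $E(4\kappa-4-x;\kappa-1-t)$ has the same ratios as $F(x;t)$
under unit shifts of $x$ and $t$.
Integration against it along $\re x=9\kappa/4$ therefore defines a map on $\Cal M$
that commutes with the $S_e$.
It sends $1$ to a constant times $B(\kappa-1-t)$, which equals $B^*(t)$ by (3).

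Suppose $B^*$ and $GB^*$ were dependent.
Then $S_1B^*=YB^*$ for some rational $Y$, and (6) gives
$$\alpha_+Y+\alpha_-/S_1^{-1}(Y)=\pm(\chi(j_4)-\alpha_0).$$
Comparing orders at $q^{1/2}=1$, we see that $Y$ is finite and nonzero there.
So $(\chi(j_4)-\alpha_0)^2-4\alpha_+\alpha_-$ is a square at $q^{1/2}=1$.
As a function of $z_4$, it has the form $(z_4+z_4^{-1}+u)^2-v$ with $v\ne0,4$,
which is not a square.
This proves the independence, and hence the freeness.
The $G1$-coordinate of $g\in\Cal E_{0,1}$ is thus $-\lambda(g)/[2]$,
which is a unit for $g=S_11$. \qed
\enddemo

On $\Omega_\delta$, put $\hat X_e(t)=X_e(q^t)\Pi(t+e)/\Pi(t)$.

\proclaim{Lemma 9}
The system $\hat X$ is invariant under the reflections, that is,
$$\hat X_{e'}(w_et)=\hat X_{e'}(t)\quad(e'\ne e),\qquad
\hat X_e(w_e(t+e))=\hat X_e(t)^{-1}.$$
\endproclaim

\demo{Proof}
By (1), the operator $\hat G=\Pi G\Pi^{-1}$ has the form
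$$\hat G={\rho(t_1+1)S_1-\rho(t_1)S_1^{-1}\over\{2t_1+1\}},$$
where $\rho$ is holomorphic and nowhere zero, and
$$\rho(a)^2=\prod_{(b,c)=(t_2,t_3),(t_5,t_6)}\{a+b-c\}\{a-b+c\}\{b+c+1+a\}\{b+c+1-a\}.$$
This product is invariant under $a\mapsto\kappa-a$ and under $w_2,\dots,w_6$.
So is $\rho$, because these maps have fixed points in the tube.
Hence $\hat G$ commutes with all $w_e$,
and by (3) the solution $(\hat B,\hat G\hat B)$ of the system is invariant.

The two sides of each asserted identity therefore act in the same way on this solution.
Reflections only invert some of the factors $D$,
so the two sides are rational matrices times a common scalar function.
They are equal by the independence in Lemma 8. \qed
\enddemo

From now on, we take
$$\kappa=N+1/s=r/s,\qquad s\equiv2\pmod4,\quad s>2.$$
Then $r$ is odd and $A$ is a primitive $2r$-th root of unity.
A triple of integers $a,b,c$ is {\it $r$-admissible}
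if it satisfies the triangle inequalities and $a+b+c\le r-2$.
We call $j$ {\it regular} if no binomial (5) with $|l|\le C_0$ vanishes at $j$,
where $C_0$ is a sufficiently large constant.

Let $j$ be regular, with $r$-admissible faces.
For the finitely many $g\in\Cal E^+$ used above,
$Fg$ is a Laurent polynomial times a quotient of shifted factorials,
and the factorials in its denominator have arguments less than $r$.
So summation over $x$ respects the relations used in Lemma 8, and
$$(R,GR)(j+e)=(R,GR)(j)X_e(q^j).\tag7$$

A tilde will denote the replacement of $\kappa$ by $1/\kappa$,
so that $\{l\}^\sim=2\sin(\pi\kappa l)$.
For an integer $k=y+l\kappa$ with $0<y<\kappa-1$ and an integer $l\ge0$, (1) gives
$$\{k\}!=(-1)^{kl}\sqrt\kappa\,\{l\}^\sim!\,\varphi(y).\tag8$$
The next proposition constructs a small solution of the adjoint system.

\proclaim{Proposition 10}
There is a meromorphic column vector $\Psi$ on $\Omega_\delta$,
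with poles only along the zeros of the binomials \rom{(5)}, such that:
\roster
\item"(a)" $\hat X_e(t)\Psi(t+e)=\Psi(t)$;
\item"(b)" the second entry of $\Psi$ is $\hat B/(i\kappa[2])$;
\item"(c)" $\Psi(w_et)=\Psi(t)$;
\item"(d)" if $j$ is regular with $r$-admissible faces,
and $t=j-\kappa m\in\Omega_\delta$ for some $m\in\Bbb Z^6$, then
$$(R,GR)(j)\,\Pi(t)\Psi(t)=\pm\kappa^{-3}\tilde R(m),$$
with a sign independent of $j$ and $m$.
\endroster
\endproclaim

\demo{Proof}
We evaluate $n,d,Q_1$ at $t$. Consider the Cauchy integral
$$k(x)={1\over i\kappa}\int_{\re u=7\kappa/4}E(u;t){\{u-Q_1\}\over\{u-x\}\{x-Q_1\}}\,du.$$
It is a function of $\zeta$, and is $O(\zeta)$ at $0$ and $O(\zeta^{-1})$ at $\infty$.
It has a simple pole at $x=Q_1$ with residue $B(t)/2\pi i$.
It extends across the contour from either side, and the two extensions differ by $\pm E$.

By (1), $1/(nE)$ has the same ratios as $F$ under all unit shifts.
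Hence $(1-\sigma^{-1})(nk)$ and $(S_e-1)(nk)$,
formed near the contour from either extension, have no jump.
They are therefore rational in $\zeta$ and lie in $\Cal E^+$,
with functions of $t$ as coefficients.
The first of them,
$$\psi(x)=n(x)k(x)-d(x)k(x-1),$$
lies in $\Cal E_{0,1}$, since the leading terms at $0$ and $\infty$ cancel.
Let $\Pi\Psi$ be the coordinate vector of $\psi$ in the basis $1,G1$.

We have $(S_e-1)\psi=(1-\sigma^{-1})(S_e-1)(nk)$, which proves (a).
The only pole of $\psi$ is at $Q_1+1$,
so $\lambda(\psi)=-B/(i\kappa)$, which proves (b).
Since the lower left entry of $X_1$ is a unit,
a solution of (a) is determined by its second entry.
So (c) follows from Lemma 9 and (3).

The left side of (d) is $\sum_xF(x)\psi(x)$,
which is the sum of the differences $(Fnk)(x)-(Fnk)(x-1)$.
It telescopes except where $x$ passes one of the lines $\re x=7\kappa/4+\kappa y$,
$y\in\Bbb Z$.
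Each passage contributes $\pm F(x;j)\,(nE)(x-\kappa y;t)$, always with the same sign.
By (8),
$$F(x;j)\,(nE)(x-\kappa y;t)=-\kappa^{-3}\tilde F(y;m).$$
For the sign we use that $\sum_iT_i$, $\sum_{k\le3}Q_k$ and
$\sum_iT_i(j)T_i(m)+\sum_{k\le3}Q_k(j)Q_k(m)$ are even.
Summation over $y$ proves (d). \qed
\enddemo

In the same way, (8) gives for each face
$$\Delta(j)=-\kappa\,\tilde\Delta(m)D(t).\tag9$$

\head 5. State sums \endhead

We repeat the last argument in many variables.
Let $X_1,\dots,X_n$ be invertible matrices of rational functions
of $q^{1/2}$ and $z_1=q^{t_1},\dots,z_n=q^{t_n}$.
For constants $u_e$ of modulus one, put
$$(\nabla_eg)(t)=u_eX_e(z)g(t+e)-g(t),$$
and suppose that these operators commute.
Let $\Phi$ be a product of binomials $1-q^lz^\lambda$, $\lambda\in\Bbb Z^n$,
such that all $\Phi X_e$ are Laurent polynomials in $z$.
Fix $\eta,c>0$ and $a\in\Bbb R^n$ with $\lambda\cdot a\notin\Bbb Z$ for all these $\lambda$.

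\proclaim{Lemma 11}
Let $\kappa=r/s$ be large.
Let $W$ be a row vector function on $(\Bbb Z/r)^n$ such that
$W(j+e)=u_eW(j)X_e(q^j)$ whenever $\Phi(q^j)\ne0$.
Let $\Xi$ be a holomorphic column vector on the tube $|\re t_e-\kappa a_e|<\eta\kappa$,
with $\nabla_e\Xi=0$ and $\|\Xi(t)\|\le He^{-c\|\im t\|}$.
Then there is a column $f$ of Laurent polynomials, with coefficients at most $\kappa^CH$,
such that
$$\sum_{j\in(\Bbb Z/r)^n}W(j)f(q^j)=\sum_{m\in(\Bbb Z/s)^n}W(j^m)\,\Xi(j^m-\kappa m),$$
where $j^m_e=\lceil\kappa(a_e+m_e)\rceil$.
The degree of $f$ is bounded in terms of the $X_e$ and $\Phi$ alone.
\endproclaim

\demo{Proof}
Choose products $P_n=1,P_{n-1},\dots,P_0$ of shifts of $\Phi$ such that
$P_{k-1}(t)$, $P_{k-1}(t+e)$ and $X_eP_{k-1}(t+e)$ are divisible by $\Phi P_k$ for all $e$.
On a thinner tube, the $P_k$ are bounded away from zero.
On formal differential forms put $\nabla=\sum_edt_e\wedge\nabla_e$, so that $\nabla^2=0$.

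We construct $k$-forms $\omega^k$ with $\nabla\omega^k=0$, starting from $\omega^0=\Xi$.
Each component of $\omega^k/P_k$ will be a Laurent polynomial
of bounded degree in $z_1,\dots,z_k$.
Its coefficients will be holomorphic in the other $t_e$,
and bounded by $\kappa^CH$ times an exponentially decaying function of their imaginary parts.
The width of the tube and the rate of decay may be halved at each step.

Given $\omega^{k-1}$, let $\xi^k$ be $P_{k-1}$ times the Cauchy transform
$${1\over2\pi i}\int{(\omega^{k-1}/P_{k-1})|_{z_k=w}\over w-z_k}\,dw$$
along the ray that corresponds to $\re t_k=\kappa a_k$.
By turning the ray through a fixed angle,
we see that the transform extends across the ray from both sides,
with a bound of the same kind that is uniform in $z_k$.
The jump of $\xi^k$ is $\pm\omega^{k-1}$.
So $\omega^k=\nabla\xi^k$, formed near the ray from either extension, has no jump.
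The quotient $\omega^k/P_k$ is holomorphic in $z_k\in\Bbb C^*$
and has polynomial growth of bounded order.
Hence it is a Laurent polynomial in $z_k$,
and its values on $|z_k|=1$ bound its coefficients.
Powers of the other $z_e$ grow only like $e^{C\|\im t\|/\kappa}$,
so the decay is preserved.

Let $\Sigma_k$ be the sum of $W(j)$ times the $dt_1\wedge\dots\wedge dt_k$-component
of $\omega^k$.
In this sum, $t_e=j_e$ runs over $\Bbb Z/r$ for $e\le k$,
while $j_e=j_e^m$ and $t_e=j_e-\kappa m_e$ with $m_e\in\Bbb Z/s$ for $e>k$.
If $g$ is a component of $\xi^k$, the choice of $P_{k-1}$ gives
$$W(j)\nabla_eg(t)=W(j+e)g(t+e)-W(j)g(t)$$
for all $j$, including the zeros of $\Phi$.
For $e<k$ these terms sum to zero, since $g$ is a Laurent polynomial in $z_e$.
For $e=k$ they telescope, except at the $s$ steps in which $q^{j_k}$ passes the ray,
and there they leave the jump of $g$.
Hence $\Sigma_k=\pm\Sigma_{k-1}$.
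We take for $f$ the coefficient of $\pm\omega^n$. \qed
\enddemo

We apply this to the triangulation $\Cal T$ of Lemma 3,
with one variable for each of its edges.
For $0\le j_e\le(r-3)/2$, put
$$W_0(j)=\prod_{\text{faces}}\Delta\ \bigotimes_{\text{tetrahedra}}(R,GR)$$
if all faces are $r$-admissible, and $W_0(j)=0$ otherwise.
Here $GR$ is defined by the insertion of links described in Section 4.

Doubling the edges of $\Cal T$ gives a framed link $\Lambda$
in the double of $M$, which is a connected sum of $V-1$ copies of $S^1\times S^2$.
The exterior of $\Lambda$ is a union of doubled tetrahedra, glued along pairs of pants,
and each of them is the exterior of a tetrahedral graph.
Color $\Lambda$ by $\nu_e-1$, where the $\nu_e$ are positive integers.
Insert the commutator of $\mu,\mu'$, divided by $\{1\}$, in some of the doubled tetrahedra.
Let $Y(\nu)$ be the $SO(3)$ invariant of the result at $A$,
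normalized to be $1$ for the empty link.
For the corresponding entry of $W_0$, the chain-mail formula [29, 30] reads
$$\sum_j\prod_e\{\nu_e(2j_e+1)\}\,W_0(j)=\pm\{1\}^{2-V}r^{V-1}Y(\nu).\tag10$$
Indeed, $\Lambda$ consists of meridians of the surgery curves dual to the edges of $\Cal T$.
These curves carry the colors $2j_e$, which gives the Hopf link factors.
Fusion at the faces splits the rest into tetrahedral graphs,
and does not touch the inserted links.

The constant in (10) is fixed by the case of the empty link.
There the left side is $\{1\}^V$ times the Turaev--Viro sum of $S^3$ over even colors.
This sum equals $w^{V-1}$, where $w=\sum_j[2j+1]^2=r/\{1\}^2$.
The same evaluation holds for any spherical fusion category [31].
We apply it to the even colors at $\tilde q=e^{2\pi i\kappa}$, which has order $s$.
There $w=s/(2\sin\pi\kappa)^2$, and so
$$\sum_m\prod_e\{2m_e+1\}^\sim\prod\tilde\Delta\prod\tilde R
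=(2\sin\pi\kappa)^{2-V}s^{V-1},\tag11$$
where $0\le m_e<s/2$ and all faces are $s$-admissible.

\demo{Proof of Theorem 2}
Put $\nu_e=N-k_e+1$ on the edges of $\Gamma$, and $\nu_e=1$ on the other edges of $\Cal T$.
Extend $W_0$ to all $j_e\in\Bbb Z/r$ so that it is odd
under each reflection $j_e\mapsto-1-j_e$. Define
$$W(j)=\prod_eq^{\nu_e(j_e+1/2)}\,W_0(j),\qquad
\Xi(t)=\prod_ee^{2\pi i(1-\nu_e/\kappa)(t_e+1/2)}\bigotimes_{\text{tetrahedra}}\Psi(t).$$

We first check the hypotheses of Lemma 11.
The tensor product of the systems $\hat X$ is rational,
because each face belongs to two tetrahedra.
The exponents in (5) have coefficient sum $2$, $1$ or $-3$.
So they stay nonconstant when edges of a tetrahedron are identified,
and we may take all $a_e=1/2+\delta/2$ and $\eta=\delta/4$.
We take $u_e=q^{\nu_e}$, and take for $\Phi$ a power of the product of the binomials (5)
with $|l|\le C_0$.
The equation for $W$ follows from (7) and,
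where some coordinates are reflected, from Lemma 9.
The equation for $\Xi$ is Proposition 10(a).

Fix $\varepsilon>0$ and angles as in Lemma 3.
By (a) and (b) of Proposition 10,
both entries of $\Psi$ are combinations of $\hat B$ and $S_1\hat B$,
with coefficients at most $\kappa^Ce^{C\|\im t\|/\kappa}$ on our tube.
The number $2\pi|1-\nu_e/\kappa|$ is less than $2\pi$ outside $\Gamma$
and is $O(1/N)$ on $\Gamma$.
For large $N$, it is therefore at most the total angle at $e$.
So Proposition 4 gives the required decay of $\Xi$, with
$$H=N^C\exp\bigl(-N(\vol(\Gamma)-2\varepsilon)/\pi\bigr).\tag12$$

We next compute the right side in Lemma 11.
If $0\le m_e<s/2$ for all $e$, then the faces of $j^m$ are $r$-admissible
exactly when those of $m$ are $s$-admissible.
In that case $j^m$ is regular, and Proposition 10(d) and (9) give
$$W_0(j^m)\bigotimes\Psi(j^m-\kappa m)
=\pm\kappa^{-|\Cal T|}\prod\tilde\Delta(m)\prod\tilde R(m),$$
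where $|\Cal T|$ is the number of tetrahedra and the sign is independent of $m$.
If $m_e$ is replaced by $s-1-m_e$, then $t_e=j_e-\kappa(s-1-m_e)$ satisfies
$$r-1-j_e=(\kappa-1-t_e)+\kappa m_e.$$
By Proposition 10(c) and (d), the expression above then only changes its sign.
The exponential factors of $W$ and $\Xi$ contribute $-\tilde q^{-m_e}$ for each edge.
So the two values $m_e$ and $s-1-m_e$ together contribute
$$\tilde q^{m_e+1}-\tilde q^{-m_e}=ie^{\pi i\kappa}\{2m_e+1\}^\sim.$$
By (11), the right side has modulus
$$\kappa^{-|\Cal T|}|2\sin\pi\kappa|^{2-V}s^{V-1}.$$

On the left side, each monomial of $f$ replaces $\nu$ by some $\nu'$
with $\nu'-\nu$ bounded.
Since $W_0$ is odd, the monomial contributes a sum (10),
up to its coefficient and a factor of modulus one.
A zero $\nu'_e$ gives zero, and a negative one is replaced by $-\nu'_e$.
We have $r/s=\kappa$, and $|2\sin\pi\kappa|/|[N]|$ is bounded above and below.
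It follows that one of a bounded number of invariants $Y(\nu')$ satisfies
$$|Y(\nu')|\ge N^{-C}H^{-1}|[N]|^{2-V}.\tag13$$
All constants here are independent of $s$.

Finally, fix $N$ and let $s$ be large.
Each of the $V$ spheres of $\partial M$ meets three strands of the double of $\Gamma$
and a bounded number of strands of bounded color.
Fuse the latter into one of the three, and cut along the sphere,
which contributes a factor $1/\Theta$.
The two halves are brackets of the kind in Lemma 6, one of them reflected.
Therefore
$$|Y(\nu')|\le N^C\max_c{|J(c)|^2\over\prod_v|\Theta_v(c)|}.\tag14$$
Here $c$ runs over the admissible colorings with $|c_e-(N-k_e)|\le K$,
and $K$ bounds all changes of color made on $\Gamma$ along the way.
By the bound on the degree of $f$, the constant $K$ does not depend on $\varepsilon$
or on the $k_e$.
Since $k_e\ge K+2$, Lemma 6 applies and these colorings are deep.

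Combine (13) and (14), multiply by $|[N]|^{V-2}$, and let $s\to\infty$.
Then $\kappa\to N$, and (12) gives
$$\max_c|\langle\Gamma,c\rangle_N|^2\ge
N^{-C}\exp\bigl(N(\vol(\Gamma)-2\varepsilon)/\pi\bigr).$$
Let $c^N$ attain the maximum.
Since $\varepsilon$ is arbitrary, Theorem 2 follows, and with it Theorem 1. \qed
\enddemo

\Refs
\widestnumber\no{31}
\ref\no1\by R.M. Kashaev\paper A link invariant from quantum dilogarithm
\jour Modern Phys. Lett. A\vol10\yr1995\endref
\ref\no2\by R.M. Kashaev\paper The hyperbolic volume of knots from the quantum dilogarithm
\jour Lett. Math. Phys.\vol39\yr1997\endref
\ref\no3\by H. Murakami and J. Murakami
\paper The colored Jones polynomials and the simplicial volume of a knot
\jour Acta Math.\vol186\yr2001\endref
\ref\no4\by Y. Yokota\paper On the volume conjecture for hyperbolic knots
\paperinfo arXiv:math/0009165\endref
\ref\no5\by T. Ohtsuki
\paper On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot
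\jour Quantum Topol.\vol7\yr2016
\moreref\paper On the asymptotic expansions of the Kashaev invariant
of hyperbolic knots with seven crossings\jour Internat. J. Math.\vol28\yr2017\endref
\ref\no6\by T. Ohtsuki and Y. Yokota
\paper On the asymptotic expansions of the Kashaev invariant of the knots with 6 crossings
\jour Math. Proc. Cambridge Philos. Soc.\vol165\yr2018\endref
\ref\no7\by Q. Chen and S. Zhu
\paper On the asymptotic expansions of various quantum invariants I, II
\paperinfo arXiv:2307.12963 and its sequel\endref
\ref\no8\by J. Murakami
\paper Complexified tetrahedrons, fundamental groups,
and volume conjecture for double twist knots\paperinfo arXiv:2501.00225\endref
\ref\no9\by R. van der Veen
\paper The volume conjecture for augmented knotted trivalent graphs
\jour Algebr. Geom. Topol.\vol9\yr2009\endref
\ref\no10\by F. Costantino
\paper $6j$-symbols, hyperbolic structures and the volume conjecture
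\jour Geom. Topol.\vol11\yr2007\endref
\ref\no11\by G. Belletti, R. Detcherry, E. Kalfagianni and T. Yang
\paper Growth of quantum $6j$-symbols and applications to the volume conjecture
\jour J. Differential Geom.\vol120\yr2022\endref
\ref\no12\by Y. Meng, B. Wu, T. Yang and Y. Yang
\paper On the volume conjectures for Dehn-filled 3-manifolds
along fundamental shadow link complements with big volume\paperinfo arXiv:2611.08517\endref
\ref\no13\by F. Costantino, F. Gu\'eritaud and R. van der Veen
\paper On the volume conjecture for polyhedra\jour Geom. Dedicata\vol179\yr2015\endref
\ref\no14\by J.E. Andersen and R. Kashaev\paper A TQFT from quantum Teichm\"uller theory
\jour Comm. Math. Phys.\vol330\yr2014\endref
\ref\no15\by F. Ben Aribi, F. Gu\'eritaud and E. Piguet-Nakazawa
\paper Geometric triangulations and the Teichm\"uller TQFT volume conjecture for twist knots
\jour Quantum Topol.\vol14\yr2023\endref
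\ref\no16\by T. Liu, S. Ming, X. Sun, B. Wu and T. Yang
\paper Turaev--Viro invariant from the modular double of $U_q\frak{sl}(2;\Bbb R)$
\paperinfo preprint, 2025\endref
\ref\no17\by K. Cho and K. Matsumoto
\paper Intersection theory for twisted cohomologies and twisted Riemann's period relations I
\jour Nagoya Math. J.\vol139\yr1995\endref
\ref\no18\by S. Garoufalidis and R. Kashaev
\paper Evaluation of state integrals at rational points
\jour Commun. Number Theory Phys.\vol9\yr2015\endref
\ref\no19\by S. Garoufalidis and D. Zagier
\paper Knots, perturbative series and quantum modularity\jour SIGMA\vol20\yr2024\endref
\ref\no20\by X. Bao and F. Bonahon\paper Hyperideal polyhedra in hyperbolic 3-space
\jour Bull. Soc. Math. France\vol130\yr2002\endref
\ref\no21\by I. Rivin\paper Volumes of degenerating polyhedra---on a conjecture of J.W. Milnor
\jour Geom. Dedicata\vol131\yr2008\endref
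\ref\no22\by R. Qiu, F. Zhang and T. Yang
\paper Hyperbolic 3-manifolds with totally geodesic boundary and angle structures
\paperinfo preprint, 2014\endref
\ref\no23\by S. Kojima
\paper Polyhedral decomposition of hyperbolic 3-manifolds with totally geodesic boundary
\jour Adv. Stud. Pure Math.\vol20\yr1992\endref
\ref\no24\by R. Frigerio and C. Petronio
\paper Construction and recognition of hyperbolic 3-manifolds with geodesic boundary
\jour Trans. Amer. Math. Soc.\vol356\yr2004\endref
\ref\no25\by J. Teschner and G. Vartanov
\paper $6j$ symbols for the modular double, quantum hyperbolic geometry,
and supersymmetric gauge theories\jour Lett. Math. Phys.\vol104\yr2014\endref
\ref\no26\by J. Murakami and A. Ushijima
\paper A volume formula for hyperbolic tetrahedra in terms of edge lengths
\jour J. Geom.\vol83\yr2005\endref
\ref\no27\by L.H. Kauffman and S. Lins
\book Temperley--Lieb recoupling theory and invariants of 3-manifolds
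\publ Princeton Univ. Press\yr1994\endref
\ref\no28\by J. March\'e and T. Paul\paper Toeplitz operators in TQFT via skein theory
\jour Trans. Amer. Math. Soc.\vol367\yr2015\endref
\ref\no29\by J. Roberts\paper Skein theory and Turaev--Viro invariants
\jour Topology\vol34\yr1995\endref
\ref\no30\by J.W. Barrett, J. Faria Martins and J.M. Garc\'{\i}a-Islas
\paper Observables in the Turaev--Viro and Crane--Yetter models
\jour J. Math. Phys.\vol48\yr2007\endref
\ref\no31\by J.W. Barrett and B.W. Westbury\paper Invariants of piecewise-linear 3-manifolds
\jour Trans. Amer. Math. Soc.\vol348\yr1996\endref
\endRefs

\enddocument
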